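# Efficient Truncated Linear Regression with Unknown Truncation and Unknown Noise Distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** In truncated linear regression, a pair $(x,y)$ with $x\in\mathbb R^k$ and $y=w\cdot x+\xi$ is recorded with a probability $s(y)$ that depends on its label. Existing polynomial-time estimators need a parametric noise model and a survival set that is known or simple. We remove both requirements. The selection rule $s$ may be any unknown measurable function, and the noise may have an unknown log-concave density. Under a quantitative condition that the noise is not Gaussian, and for a class of unknown feature distributions that contains all isotropic log-concave ones, we estimate $w$ to error $\varepsilon$ in polynomial time from $O(k/\varepsilon^2)$ samples. This is the optimal order even without truncation. For Gaussian features, the same holds for every non-Gaussian noise law, including discrete and heavy-tailed laws. Gaussian noise is a true exception, since it leaves $\|w\|$ unidentifiable. We also show that weakening log-concavity to unimodality makes the problem as hard as worst-case lattice problems.

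## 1 Introduction

Data sets are often filtered by the quantity that one hopes to explain. Incomes decide who enters a survey, and brightness decides which stars enter a catalogue. Least squares is biased on such data, and corrections go back to Tobin [Tob58] and Amemiya [Ame73]. These corrections use two facts that an analyst rarely has: the rule by which data were removed, and the distribution of the noise.

Algorithmic work has weakened these requirements in stages. Daskalakis, Gouleakis, Tzamos and Zampetakis [DGTZ19] gave an efficient estimator for a known survival set and known noise variance. Daskalakis, Stefanou, Yao and Zampetakis [DSYZ21], whose work is our starting point, allowed the variance to be unknown. Unknown survival sets of low complexity were treated for Gaussian features in [LMZ24, VW26], and unknown unions of intervals for sub-Gaussian features in [KMKC26]. All of these regression results assume Gaussian noise. Classical rank estimators [BCY83, HP94] allow unknown noise but need the truncation point.

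Two works are closest to the case where neither is known. Zhang et al. [ZZH+16] study when smooth additive noise models are identifiable under selection on the outcome, and the role of non-Gaussianity in identification goes back to them. They propose estimators, but no sample or running time bounds. Chen et al. [CLYZ17] prove that maximum rank correlation is asymptotically normal under unknown selection and log-concave noise. Their estimator maximizes a discontinuous objective in fixed dimension and recovers $w$ only up to scale.

**Overview of our results.** We estimate the whole vector $w$ when the selection rule, the noise law and the feature law are all unknown. To our knowledge, these are the first polynomial-time and finite-sample guarantees for this problem. A parameter $K$, defined in Section 2, measures how regular the features are, how much data survives, and how far the noise is from Gaussian.

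**Informal Theorem 1.1 (Estimation).** *For log-concave, non-Gaussian noise and any selection rule, $w$ can be estimated to error $\varepsilon$ in polynomial time from $\mathrm{poly}(K)\,k/\varepsilon^2$ samples. If the survival set is an unknown union of at most $K$ intervals, Gaussian noise of unknown variance is allowed too.*

The first bound does not depend on the complexity of the survival set, which may even be nowhere dense. In contrast, the mean of a Gaussian cannot be estimated under an arbitrary unknown truncation [DGTZ18].

**Informal Theorem 1.2 (Arbitrary noise).** *Let the features be Gaussian with unknown mean and covariance. For every fixed non-Gaussian noise law and every fixed nonzero selection rule, $O(k/\varepsilon^2)$ samples and polynomial time suffice.*

**Informal Theorem 1.3 (Limits).** *With Gaussian noise and arbitrary selection, $w$ is not identifiable. Under standard lattice assumptions, Informal Theorem 1.1 fails for symmetric unimodal noise, even if the noise is known and the survival set is a known half-line.*

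**Techniques.** The likelihood approach of [DGTZ19, DSYZ21] does not apply, because the likelihood now contains unknown functions. Nor can an arbitrary survival set be learned first. We instead estimate the direction and the length of $w$ separately, and never estimate the selection rule or the noise.

For the direction, we use the fact that log-concave noise keeps $y$ stochastically increasing in $w\cdot x$ after any selection. This fact also underlies [CLYZ17]. Given a guess $\theta$, we compare samples with nearly equal $\theta\cdot x$. Their covariance with the label points towards $w$, and following it converges linearly. The step combines ideas from the Isotron [KS09] and from pairwise differencing [HP05].

The length is the main difficulty. Write $w\cdot x=\lambda z$ with $z$ known, and let $c$ be a guess for $\lambda$. Choose three labels $y_1,y_2,y_3$, a number $u$, and three feature values with $cz_i=u-y_i$. Pairing $z_i$ with $y_j$ gives the residual
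$$y_j-cz_i=y_i+y_j-u,$$
which is symmetric in $i$ and $j$. So the two data sets
$$\{(z_1,y_2),(z_2,y_3),(z_3,y_1)\}\qquad\text{and}\qquad\{(z_2,y_1),(z_3,y_2),(z_1,y_3)\}$$
have the same features, the same labels and the same residuals. If $c=\lambda$, they are equally likely, whatever the three unknown functions are. We call these six points a *hexagon*. The identity is a relative of Kolmogorov's cycle criterion and of the Thomsen condition in web geometry. We prove that for non-Gaussian noise it fails by an amount proportional to $|c-\lambda|$, and that the failure can be measured at rate $n^{-1/2}$.

**Roadmap.** Section 2 gives the model. Sections 3 and 4 state and prove the main theorem. Section 5 treats arbitrary noise, Section 6 unions of intervals, and Section 7 the lower bounds.

## 2 Models and assumptions

Let $k\ge2$ and let $s:\mathbb R\to[0,1]$ be measurable. Each sample is produced as follows.

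1. Draw $x\sim P_0$ and $\xi\sim F$ independently. Set $t=w\cdot x$ and $y=t+\xi$.
2. With probability $s(y)$, output $(x,y)$. Otherwise return to step 1.

Truncation to a set $S$ is the case $s=\mathbf 1_S$. None of $w,P_0,F,s$ is known. We write $\mathbb E_0$ for expectation before selection, $\mathbb E$ for expectation after it, and $a=\mathbb E_0s(y)$ for the survival probability. If $F$ has density $f=e^{-V}$, the observed law is
$$a^{-1}P_0(dx)\,s(y)\,f(y-t)\,dy.\tag{2.1}$$
Any intercept is part of $F$. We do not try to estimate $F$, because multiplying $P_0,f,s$ by $e^{ct},e^{c\xi},e^{-cy}$ leaves (2.1) unchanged.

The algorithm is given an integer $K\ge2$ for which the following assumptions hold. We write $p\pm r$ for the interval $[p-r,p+r]$.

**Assumption 2.1 (Normalization).** We have $1/K\le\|w\|\le K$. For every unit vector $v$, $\mathbb E_0(v\cdot x)^2\le K$, and $v\cdot x$ has density at most $K$ under $P_0$. The function $f$ has total variation at most $K$.

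In particular $f\le K$. A log-concave density has total variation $2\sup f$.

**Assumption 2.2 (A visible window).** There are $t_0,y_0\in[-K,K]$ and $r\in[1/K,1]$ such that, with $e_0=y_0-t_0$:

- (i) $\int_{y_0\pm r}s\ge1/K$;
- (ii) $f\ge1/K$ on $e_0\pm8r$;
- (iii) for each unit $v\perp w$ there is $m_v\in[-K,K]$ such that, under $P_0$, the pair $(t,v\cdot x)$ has density at least $1/K$ on $(t_0\pm8r)\times(m_v\pm1/K)$.

**Assumption 2.3 (Non-Gaussianity).** For every polynomial $q$ of degree at most two, $\sup_{e_0\pm r}|V-q|\ge1/K$.

The location of the window is unknown, and we need no lower bound on the survival probability of each $x$. The density need not be differentiable. For instance, Laplace noise qualifies when its kink is inside the window. The next lemma, proved in Appendix A, gives examples in which $K$ does not depend on the dimension.

**Lemma 2.4.** *Let $P_0$ be isotropic and log-concave, and let $1/\beta\le\|w\|\le\beta$.*

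- *(a) If $V$ is finite, convex and not a polynomial of degree at most two on any interval, and $\int s>0$, the assumptions hold with $K$ depending only on $f,s,\beta$.*
- *(b) For standard logistic noise and any $s$, they hold with $K=\mathrm{poly}(\beta/a)$.*
- *(c) For noise $\mathcal N(0,\sigma^2)$ with $1/\beta\le\sigma\le\beta$, they hold with $K=\mathrm{poly}(\beta/a)$ if Assumption 2.3 is required only for affine $q$.*

**Conventions.** We write $A\lesssim B$ if $A\le K^CB$ for an absolute constant $C$, which may change from line to line. Assumption 2.2 gives $a\gtrsim1$. If $f$ is log-concave, then $V$ is convex and $|V|\le\log K$ on $e_0\pm8r$. Hence
$$V'\text{ is nondecreasing and }|V'|\lesssim1\quad\text{on }e_0\pm4r,\tag{2.2}$$
where $V'$ is the right derivative. We regard $V''$ as a nonnegative measure. Comparing $V$ with its tangent at $e_0$, and using Assumption 2.3 for affine $q$, gives
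$$V''(e_0\pm r)\ge1/K.\tag{2.3}$$
Running times count arithmetic operations, including rounding.

## 3 Main Result

**Theorem 3.1.** *Let $f$ be log-concave and let Assumptions 2.1–2.3 hold. For $\varepsilon\in(0,1)$, Algorithm 1 uses $\mathrm{poly}(K)\,k/\varepsilon^2$ samples and time $\mathrm{poly}(K)(k^2/\varepsilon^2+1/\varepsilon^5)$. With probability at least $0.9$, its output satisfies $\|\hat w-w\|\le\varepsilon$.*

Let $\varphi(y)$ be $y$ clipped to $[-2K,2K]$. For a unit vector $\theta$ and a width $h$, the *bin* of a sample is $B=\lfloor\theta\cdot x/h\rfloor$. Primes denote an independent copy. Define
$$G(\theta,h)=h^{-1}\,\mathbb E\big[\mathbf 1\{B=B'\}\,(\varphi(y)-\varphi(y'))\,(x-x')\big].$$
Let $\hat G(\theta,h)$ be the corresponding average over all pairs of distinct samples in a batch.

> **Algorithm 1.** Every step uses fresh samples. The parameters are set in Section 4.
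>
> 1. *Initialization.* Average $(\varphi(y)-\varphi(y'))(x-x')$ over $\mathrm{poly}(K)$ independent pairs, and normalize to get $\theta_0$.
> 2. *Direction.* For $j=0,\dots,T-1$, draw $n_j$ samples and let $\theta_{j+1}$ be the normalization of $\theta_j+\eta(I-\theta_j\theta_j^\top)\hat G(\theta_j,h_j)$.
> 3. *Scale.* Put $z=\theta_T\cdot x$. Over a grid of values $c$, find a minimizer $\hat c$ of $\max_Q|\hat D_Q(c)|$, where $\hat D_Q$ is the empirical version of the hexagon statistic (4.6).
> 4. Return $\hat w=\hat c\,\theta_T$.

**Remark 3.2.** The order $k/\varepsilon^2$ is the classical minimax order for untruncated regression with, say, logistic noise. To raise the success probability to $1-\delta$, repeat the algorithm $O(\log(1/\delta))$ times and keep an output within $2\varepsilon$ of more than half of the outputs. The ball of radius $3\varepsilon$ around it is a finite-sample confidence region of level $1-\delta$.

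## 4 Proof of Theorem 3.1

The proof has five steps.

1. Section 4.1 shows that the label still increases with $t$ after selection.
2. Section 4.2 uses this to estimate $\theta^*=w/\|w\|$.
3. Section 4.3 shows that hexagons detect every wrong scale.
4. Section 4.4 turns this into an estimator of the scale.
5. Section 4.5 combines the two estimates.

### 4.1 Monotonicity survives selection

Define the antisymmetric function
$$\Gamma(t,t')=\iint(\varphi(y)-\varphi(y'))\,s(y)s(y')\,f(y-t)f(y'-t')\,dy\,dy'.$$

**Lemma 4.1.** *We have $|\Gamma(t,t')|\lesssim|t-t'|$, and $\Gamma(t,t')\ge0$ for $t\ge t'$. There is a function $g\ge0$, supported on $t_0\pm2r$, with $\int g\gtrsim1$ and*
$$\Gamma(t,t')\ge\int_{t'}^tg\qquad\text{for all }t'<t\text{ in }t_0\pm3r.$$

*Proof.* The first claim follows from $\Gamma(t',t')=0$ and $\int|f(y-t)-f(y-t')|\,dy\le K|t-t'|$. Next, symmetrizing gives
$$\Gamma(t,t')=\iint_{y>y'}(\varphi(y)-\varphi(y'))s(y)s(y')\big[f(y-t)f(y'-t')-f(y-t')f(y'-t)\big]\,dy\,dy'.$$
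For $t\ge t'$ the bracket is nonnegative by log-concavity. Suppose that $y,y'\in y_0\pm r$ and $t,t'\in t_0\pm3r$. By Assumption 2.2(ii) and $e^p-1\ge p$, the bracket is at least
$$K^{-2}\int_{t'}^t\big[V'(y-\tau)-V'(y'-\tau)\big]\,d\tau.$$
So for $\tau\in t_0\pm2r$ we may take
$$g(\tau)=K^{-2}\iint_{y'<y\text{ in }y_0\pm r}(y-y')\,s(y)s(y')\,\big[V'(y-\tau)-V'(y'-\tau)\big]\,dy\,dy'.$$
For each $e\in e_0\pm r$, the values $\tau$ with $y'-\tau<e\le y-\tau$ form an interval of length $y-y'$ inside $t_0\pm2r$. Fubini's theorem therefore gives
$$\int g\ge K^{-2}\,V''(e_0\pm r)\iint_{y'<y\text{ in }y_0\pm r}(y-y')^2s(y)s(y')\,dy\,dy'.$$
The probability density proportional to $s$ on $y_0\pm r$ is at most $K$, so its variance is at least $1/(12K^2)$. Together with (2.3) and Assumption 2.2(i), this gives $\int g\gtrsim1$. ∎

### 4.2 Estimating the direction

**Lemma 4.2.** *Let $\theta$ be a unit vector at angle $\vartheta$ from $\theta^*$, let $h\le1$, and put $G=G(\theta,h)$.*

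- *(a) $\|G\|\lesssim h+\sin\vartheta$ and $|\theta\cdot G|\lesssim h(h+\sin\vartheta)$.*
- *(b) $\theta^*\cdot G\ge0$. If $\sin\vartheta\ge16K^2h$, then $\theta^*\cdot G\gtrsim\sin^2\vartheta$.*
- *(c) With $n\ge2/h$ samples, $\mathbb E\|\hat G-G\|^2\lesssim k/n$.*

*Proof.* By (2.1),
$$G=(a^2h)^{-1}\,\mathbb E_0\big[\mathbf 1\{B=B'\}\,\Gamma(t,t')\,(x-x')\big].\tag{4.1}$$
Each bin has $P_0$-mass at most $Kh$. So for every unit $v$,
$$\mathbb E_0\big[\mathbf 1\{B=B'\}\big(1+(v\cdot(x-x'))^2\big)\big]\le Kh(1+4K)\lesssim h.\tag{4.2}$$
Write $\theta^*=\cos\vartheta\,\theta+\sin\vartheta\,\theta^\perp$, with $\theta^\perp$ a unit vector orthogonal to $\theta$.

(a) When $B=B'$, we have $|\theta\cdot(x-x')|\le h$, and hence $|\Gamma(t,t')|\lesssim h+\sin\vartheta\,|\theta^\perp\cdot(x-x')|$. Both bounds follow from (4.1), (4.2) and Cauchy–Schwarz.

(b) The integrand of $\theta^*\cdot G$ is nonnegative. By Lemma 4.1,
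$$\theta^*\cdot G\gtrsim h^{-1}\int g(\tau)\;\mathbb E_0\big[(t-t')\,\mathbf 1\{B=B',\ t'<\tau<t,\ t,t'\in t_0\pm3r\}\big]\,d\tau.\tag{4.3}$$
Fix $\tau\in t_0\pm2r$ and put $b=K^{-2}$. By Assumption 2.2(iii), the projection of $x$ on the plane of $\theta$ and $\theta^*$ has density at least $K^{-2}$ on a disc of radius $b$ whose center has $t=\tau$. On this disc, $t\in t_0\pm3r$.

Let $(p,q)$ be coordinates along $(\theta,\theta^\perp)$, measured from the center. The disc contains the two rectangles
$$R_\pm=\{|p|\le b\sin\vartheta/8,\ \ b/4\le\pm q\le b/2\}.$$
On $R_\pm$ we have $\pm(t-\tau)\ge\|w\|\,b\sin\vartheta/8$. Since $\sin\vartheta\ge16h/b$, their common range of $p$ contains at least $b\sin\vartheta/(8h)$ complete bins. Each such bin meets each rectangle in mass $\gtrsim h$. The expectation in (4.3) is thus
$$\gtrsim\ \sin\vartheta\cdot\frac{\sin\vartheta}{h}\cdot h^2,$$
which proves (b).

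(c) Let $H$ be the kernel of the U-statistic $\hat G$. By (4.2), $\mathbb E\|H\|^2\lesssim k/h$. The kernel vanishes unless $B'=B$, an event of conditional probability $\lesssim h$. So Cauchy–Schwarz gives $\mathbb E\|\mathbb E[H\mid x,y]\|^2\lesssim k$. Hoeffding's variance formula now gives $\mathbb E\|\hat G-G\|^2\lesssim k/n+k/(n^2h)$. ∎

**Proposition 4.3.** *For $\delta\in(0,1)$, steps 1 and 2 can be run with $\lesssim k/\delta^2$ samples so that $\|\theta_T-\theta^*\|\le\delta$ with probability at least $0.98$.*

*Proof.* Let $G_\infty=\mathbb E[(\varphi(y)-\varphi(y'))(x-x')]$. Dropping the indicator in (4.1) shows that $\theta^*\cdot G_\infty\ge h\,\theta^*\cdot G(\theta,h)$. Taking $\theta\perp\theta^*$ and $h=1/(16K^2)$ gives $\theta^*\cdot G_\infty\gtrsim1$. The $\theta^*$-component of one pair has variance $\lesssim1$. So $\mathrm{poly}(K)$ pairs give $\theta_0\cdot\theta^*>0$ with probability $0.99$. In that case $\delta_0^2\le2$, where $\delta_j=\|\theta_j-\theta^*\|$.

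Suppose that $\delta_j^2\le2$, so that $\delta_j^2/2\le\sin^2\vartheta_j\le\delta_j^2$. Suppose also that $\|\hat G-G\|\le h_j$ in round $j$. Put $\hat G^\perp=(I-\theta_j\theta_j^\top)\hat G$. By Lemma 4.2 and the AM–GM inequality, there is $A=K^C\ge3$ with
$$\theta^*\cdot\hat G^\perp\ge\delta_j^2/A-Ah_j^2,\qquad\|\hat G^\perp\|^2\le A(\delta_j^2+h_j^2).$$
The vector $\theta_j+\eta\hat G^\perp$ has norm at least one. Normalizing it is therefore a projection on the unit ball, which does not increase the distance to $\theta^*$. With $\eta=A^{-2}$ and $\mu=A^{-3}/2$, we get
$$\delta_{j+1}^2\le\delta_j^2-2\eta\,\theta^*\cdot\hat G^\perp+\eta^2\|\hat G^\perp\|^2\le(1-2\mu)\delta_j^2+h_j^2.$$
Set $h_j^2=2\mu(1-\mu)^j$. By induction, $\delta_j^2\le2(1-\mu)^j$. Let $T$ be the first index at which this bound is at most $\delta^2$. Then $h_T\gtrsim\delta$.

Finally, take $n_j=\lceil A'k/(h_jh_T)\rceil$. By Lemma 4.2(c), the bound $\|\hat G-G\|\le h_j$ fails with probability $\lesssim h_T/(A'h_j)$. We have $\sum_{j<T}h_T/h_j\le2/\mu$. So a suitable $A'=K^C$ makes the total failure probability at most $0.01$, and $\sum_jn_j\lesssim k/\delta^2$. ∎

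### 4.3 Hexagons detect a wrong scale

This subsection and the next do not use log-concavity. We state them for a scalar problem, so that Section 5 can reuse them.

**Definition 4.4.** Let $(z,t)$ be a pair of real random variables independent of $\xi$. Let $y=t+\xi$, and let $(z,y)$ be observed after selection by $s$. This problem is *regular, with slope $\lambda$ and mismatch $h$*, if:

- (R1) $1/K\le|\lambda|\le K$, $\ a\ge1/K$, $\ \mathbb E_0|z|\le K$ and $\mathbb E_0|t-\lambda z|\le Kh$;
- (R2) before selection, $z$ has density at most $K$, and $\lambda z$ has density at least $1/K$ on $t_0\pm7r$;
- (R3) $f$ has total variation at most $K$, and Assumptions 2.2(i), 2.2(ii) and 2.3 hold;
- (R4) on $e_0\pm4r$, the function $V$ is $K$-Lipschitz and $V'$ has total variation at most $K$.

For a guess $c$, put $\rho=\lambda/c$. The true residuals of a hexagon are $e_{ij}=y_j-\rho(u-y_i)$ for $i\ne j$. With indices modulo 3, define
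$$\Xi(u,y_1,y_2,y_3)=\sum_{i=1}^3\big[V(e_{i,i+1})-V(e_{i+1,i})\big].$$
Since $e_{i,i+1}-e_{i+1,i}=(1-\rho)(y_{i+1}-y_i)$, we have $\Xi=(1-\rho)H_V$, where
$$H_V=\sum_{i=1}^3(y_{i+1}-y_i)\int_0^1V'\big(\tau e_{i,i+1}+(1-\tau)e_{i+1,i}\big)\,d\tau.\tag{4.4}$$
Expanding powers in $\Xi$ shows that $H_V=0$ when $V$ is a polynomial of degree at most two, and that
$$H_V=3\rho\,(y_2-y_1)(y_3-y_1)(y_3-y_2)\qquad\text{when }V(e)=e^3.\tag{4.5}$$

**Lemma 4.5.** *There is a mesh $\Delta=K^{-C}$ with the following property. Assume (R3) and (R4), and let $\rho\ne1$ satisfy $K^{-2}\le|\rho|\le K^2$. Then some cube $Q=U\times Y_1\times Y_2\times Y_3$ of the grid $\Delta\mathbb Z^4$ satisfies:*

- *(a) $Y_i\subset y_0\pm2r$ and $\int_{Y_i}s\gtrsim1$ for each $i$;*
- *(b) all $e_{ij}$ lie in $e_0\pm4r$ throughout $Q$;*
- *(c) $\Xi$ has constant sign on $Q$, and $|\Xi|\gtrsim|1-\rho|$ there.*

*Proof. Step 1: a large third derivative.* Let $\chi$ be a fixed smooth probability density on $[-1,1]$, rescaled to have support $[-\nu,\nu]$ with $\nu=1/(2K^2)$. Put $\tilde V=V*\chi$. On $e_0\pm3r$ we have $|\tilde V-V|\le1/(2K)$ and $|\tilde V^{(4)}|\lesssim1$. By Assumption 2.3, $\tilde V$ differs from its second-order Taylor polynomial at $e_0$ by at least $1/(2K)$ somewhere on $e_0\pm r$. Hence $|\tilde V'''(e_1)|\ge1/K$ for some $e_1\in e_0\pm r$.

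*Step 2: three cells that survive.* Let $d=r/N$, where $N$ is a power of $K$ fixed in Step 3, and let $\sigma=1/(2K)$. Some interval of length $d$ in $y_0\pm r$ has $\int s\ge\sigma d$. Let $\Delta\le\sigma d/8$. Call a grid cell of length $\Delta$ *heavy* if the integral of $s$ over it is at least $\sigma\Delta/4$.

At most $2d/\Delta$ cells meet the interval, and those that are not heavy contribute at most $\sigma d/2$. So at least $\sigma d/(2\Delta)\ge4$ of them are heavy. Let $Y_1,Y_2,Y_3$ be the first, a median and the last of these. Their left endpoints $\bar y_1<\bar y_2<\bar y_3$ have mutual distances between $\sigma d/8$ and $2d$.

*Step 3: a lower bound on average.* Define $u(e)$ by $e=\bar y_1-\rho(u(e)-\bar y_1)$. At the point $(u(e),\bar y)$,
$$e_{ij}=e+(\bar y_j-\bar y_1)+\rho(\bar y_i-\bar y_1).$$
The offsets from $e$ do not depend on $e$ and are at most $4K^2d$ in absolute value. Expand $\tilde V'$ to second order around $e_1$ in (4.4), and use (4.5). This gives
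$$|H_{\tilde V}(u(e_1),\bar y)|\ge\frac{|\rho|}{2K}\Big(\frac{\sigma d}{8}\Big)^3-K^Cd^4.$$
Fix $N$ so large that the second term is at most half of the first and $8K^2d\le r$. The right side is then at least some $\kappa\gtrsim1$ that does not depend on $\Delta$ or $\rho$. Convolution commutes with translation, so
$$\int|H_V(u(e),\bar y)|\,\chi(e_1-e)\,de\ge\kappa.$$

*Step 4: from a point to a cube.* Let $\Omega(e)$ be the largest change in $H_V$ when each coordinate of $(u(e),\bar y)$ moves by at most $\Delta$. In (4.4), each coefficient then moves by at most $2\Delta$, and each argument of $V'$ by at most $\omega=3K^2\Delta$. For $|e-e_1|\le\nu$, all arguments stay in $e_0\pm4r$.

The variation of $V'$ on a sliding interval of radius $\omega$, integrated over the position of that interval, is at most $2\omega K$. Since $\chi\lesssim1$, it follows that
$$\int\Omega(e)\,\chi(e_1-e)\,de\lesssim\Delta.$$
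Choose $\Delta=K^{-C}$ so that this integral is at most $\kappa/2$. Then some $e\in e_1\pm\nu$ has $|H_V(u(e),\bar y)|-\Omega(e)\ge\kappa/2$. Take $U$ to be the grid cell that contains $u(e)$. ∎

By (a) and (b), $\rho(u-y_i)=y_j-e_{ij}$ lies in $t_0\pm6r$ on $Q$. In particular $Q\subset[-5K^3,5K^3]^4$. From now on, $Q$ ranges over the half-open grid cubes in this box. There are $\lesssim1$ of them.

### 4.4 Estimating the scale

Let $\Delta/h$ be an integer, with $h\le K^{-3}$. The *candidates* are the numbers $c\in h\mathbb Z$ with $1/K\le|c|\le K$. Fix a candidate. For $\zeta,y\in h\mathbb Z$, let $P(\zeta,y)$ be the observed probability that $cz\in[\zeta,\zeta+h)$ and the label lies in $[y,y+h)$. The *hexagon statistic* is
$$D_Q(c)=h^{-2}\sum_{(u,y_1,y_2,y_3)\in Q\cap h\mathbb Z^4}\Big[\prod_{i=1}^3P(u-y_i,y_{i+1})-\prod_{i=1}^3P(u-y_{i+1},y_i)\Big].\tag{4.6}$$
To form $\hat D_Q(c)$, draw three independent batches of $n=h^{-2}$ samples. Replace the $i$th factor of each product by its empirical frequency in batch $i$. Put $\hat L(c)=\max_Q|\hat D_Q(c)|$.

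**Lemma 4.6.** *In a regular problem with mismatch $h$, there is $\kappa\gtrsim1$ such that:*

- *(a) every candidate satisfies $\hat L(c)\ge\kappa|c-\lambda|-Z(c)$, where $\mathbb EZ(c)^2\lesssim h^2$;*
- *(b) some candidate $c_0$ satisfies $\mathbb E\hat L(c_0)^2\lesssim h^2$.*

*Proof.* We use three facts. Every cell has $P(\zeta,y)\lesssim h^2$. In either product of (4.6), fixing one cell leaves at most $h^{-2}$ choices of $(u,y_1,y_2,y_3)$. Fixing two cells determines $(u,y_1,y_2,y_3)$, and hence the third cell.

*Variance.* Each of the two sums in $\hat D_Q$ is an unbiased three-sample U-statistic whose kernel takes the values $0$ and $h^{-2}$. Given one sample, the conditional mean of the kernel is $\lesssim h^{-2}\cdot h^{-2}\cdot h^4=1$. Given two samples, it is $\lesssim h^{-2}\cdot h^2=1$. The second moment of the kernel is $\lesssim h^{-2}$. Therefore
$$\mathrm{Var}\,\hat D_Q(c)\lesssim n^{-1}+n^{-2}+n^{-3}h^{-2}\lesssim h^2.\tag{4.7}$$

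*Approximation.* Let $\pi(\zeta)=P_0(cz\in[\zeta,\zeta+h))$ and $\bar s(y)=\int_y^{y+h}s$. For $|\rho|\le K^2$, put
$$P_\rho(\zeta,y)=a^{-1}\pi(\zeta)\,\bar s(y)\,f(y-\rho\zeta).$$
This is also $\lesssim h^2$. Let $\lfloor\cdot\rfloor_h$ denote rounding down to $h\mathbb Z$. Then
$$\sum_{\zeta,y}|P-P_\rho|\le a^{-1}\mathbb E_0\int\big|f(y-t)-f(\lfloor y\rfloor_h-\rho\lfloor cz\rfloor_h)\big|\,dy.$$
The integrand is at most the variation of $f$ on $(y-t)\pm\omega$, where $\omega=h+|t-\rho\lfloor cz\rfloor_h|$. So the inner integral is at most $2K\omega$, and the sum is $\lesssim h+\mathbb E_0|t-\rho cz|$.

Let $D_{Q,\rho}$ be (4.6) with $P_\rho$ in place of $P$. Replacing one factor at a time and using the facts above gives
$$|D_Q(c)-D_{Q,\rho}|\lesssim h+\mathbb E_0|t-\rho cz|.\tag{4.8}$$

*Signal.* The factors $\pi$ and $\bar s$ are common to the two products, so
$$D_{Q,\rho}=\frac1{a^3h^2}\sum_{Q\cap h\mathbb Z^4}\ \prod_i\pi(u-y_i)\bar s(y_i)\ \Big[\prod_if(e_{i,i+1})-\prod_if(e_{i+1,i})\Big].\tag{4.9}$$
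This vanishes for $\rho=1$. Take a candidate $c_0$ within $h$ of $\lambda$. Then (4.7), and (4.8) with $\rho=1$, prove (b).

For (a), we may assume $c\ne\lambda$. Take $\rho=\lambda/c$ and the cube of Lemma 4.5. On this cube the bracket in (4.9) has constant sign, and its size is at least $K^{-3}|\Xi|\gtrsim|1-\rho|$. By (R2), each $\pi(u-y_i)$ is $\gtrsim h$. There are $\Delta/h$ values of $u$, and the sum of $\bar s(y_i)$ over $y_i$ equals $\int_{Y_i}s\gtrsim1$. Hence
$$|D_{Q,\rho}|\gtrsim h^{-2}\cdot h^{-1}\cdot h^3\,|1-\rho|\gtrsim|c-\lambda|.$$
Now (4.7) and (4.8) prove (a), with $Z(c)=|\hat D_Q(c)-D_{Q,\rho}|$. ∎

**Proposition 4.7.** *For $\varepsilon\in(0,1)$ there is $h\gtrsim\varepsilon$, with $h\le\varepsilon$, such that in every regular problem with mismatch $h$ a minimizer $\hat c$ of $\hat L$ satisfies $|\hat c-\lambda|\le\varepsilon$ with probability at least $0.98$. Computing it takes $\lesssim\varepsilon^{-2}$ samples and time $\lesssim\varepsilon^{-5}$.*

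*Proof.* The conclusion holds if $\hat L(c_0)<\kappa\varepsilon/2$ and every candidate with $|c-\lambda|>\varepsilon$ has $Z(c)\le\kappa|c-\lambda|/2$. By Markov's inequality for the squares, one of these conditions fails with probability
$$\lesssim\frac{h^2}{\varepsilon^2}+\sum_{c\in h\mathbb Z,\ |c-\lambda|>\varepsilon}\frac{h^2}{(c-\lambda)^2}\lesssim\frac h\varepsilon.$$
Take $h$ of order $\varepsilon/K^C$. There are $\lesssim1/h$ candidates, and each requires $\lesssim h^{-4}$ operations. ∎

### 4.5 Completing the proof

Run Proposition 4.3 with $\delta=h$, where $h\le K^{-C}$ is chosen below, and condition on its success. Put $z=\theta_T\cdot x$ and $\lambda=\|w\|$. Then $\mathbb E_0|t-\lambda z|\le K^{3/2}h$.

We can write $\lambda z=t\cos\vartheta+\lambda\sin\vartheta\,(v\cdot x)$, with a unit vector $v\perp w$ and $\vartheta=O(h)$. If $\lambda z\in t_0\pm7r$ and $v\cdot x\in m_v\pm1/K$, then $t\in t_0\pm8r$. Integrating Assumption 2.2(iii) over $v\cdot x$ shows that $\lambda z$ has density at least $2/K^2$ on $t_0\pm7r$. Property (R4) follows from (2.2).

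The scalar problem is therefore regular once $K$ is replaced by a fixed power of $K$. Choose $h$ by Proposition 4.7 for this parameter and accuracy $\varepsilon/(2K)$. With probability at least $0.96$,
$$\|\hat w-w\|\le|\hat c-\lambda|+\lambda\|\theta_T-\theta^*\|\le\varepsilon.$$
The sample bound follows from the two propositions. Each $\hat G$ is computed by sorting the samples into bins and summing $1$, $\varphi(y)$, $x$ and $\varphi(y)x$ in each bin. This gives the stated running time. ∎

## 5 Arbitrary Noise with Gaussian Features

For Gaussian features we need no density, moment or shape condition on the noise.

**Theorem 5.1.** *Let $F$ be any law on $\mathbb R$ that is neither Gaussian nor a point mass. Let $\int s>0$ and $K\ge2$. There is $M=M(F,s,K)$, independent of $k$, with the following property. Suppose that $1/K\le\|w\|\le K$ and $P_0=\mathcal N(m,\Sigma)$, where $\|m\|\le K$ and $I/K\preceq\Sigma\preceq KI$. An algorithm given only $M$ and $\varepsilon$ achieves the guarantees of Theorem 3.1, with $M$ in place of $K$.*

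The constant $M$ comes from a compactness argument and is not explicit. Any larger integer also works.

*Proof. Direction.* Let $m_t$ and $v_t$ be the mean and variance of $t$ before selection. They lie in a compact subset of $\mathbb R\times(0,\infty)$ determined by $K$. The vector $x-\Sigma w\,t/v_t$ is independent of $(t,y)$, both before and after selection, and it is orthogonal to $w$. So, under the observed law,
$$\mathrm{Cov}(x)\,w=\frac{\mathrm{Var}(t)}{v_t}\Sigma w,\qquad\mathrm{Cov}(x,\mathbf 1\{y\le\tau\})=\frac{\mathrm{Cov}(t,\mathbf 1\{y\le\tau\})}{v_t}\Sigma w.$$
The least squares slope of $\mathbf 1\{y\le\tau\}$ on $x$ is therefore $b(\tau)w$, where $b(\tau)=\mathrm{Cov}(t,\mathbf 1\{y\le\tau\})/\mathrm{Var}(t)$. Proportionality of this kind is classical [Gol81, Bri82]. We need to show that $b$ is not identically zero.

Before selection, $y$ has a positive real-analytic density $q$, because its law is a Gaussian convolution. Differentiating that convolution gives Tweedie's formula
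$$\mathbb E[t\mid y]=m_t-v_t\,q'(y)/q(y),$$
and selection on $y$ does not change this conditional mean. If $b\equiv0$, then $q'/q$ is constant almost everywhere on $\{s>0\}$. By analyticity it is then constant on $\mathbb R$, which is impossible for a probability density.

The quantities $a>0$ and $b(\tau)$ are continuous in $(m_t,v_t,\tau)$. By compactness, for all large $M\ge K$ we have $a\ge1/M$, and $|b(\tau)|\ge1/M$ for some $\tau\in M^{-1}\mathbb Z\cap[-M,M]$.

The observed law of $x$ is at most $MP_0$. It is therefore sub-Gaussian with norm $\mathrm{poly}(M)$. Its one-dimensional projections have density at most $\mathrm{poly}(M)$, so its covariance is at least $I/\mathrm{poly}(M)$. For $n\ge k$, a sub-Gaussian sample covariance has expected operator-norm error $O(\sqrt{k/n})$ times the squared sub-Gaussian norm [Ver18, §4.7]. Thus $\mathrm{poly}(M)k/\delta^2$ samples estimate all the slopes on this grid to error $\delta/(10MK)$, with probability $0.98$. Normalize the longest estimate. The result $\hat\theta$ is within $\delta$ of $\theta^*$ or of $-\theta^*$.

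*Scale.* Condition on $\hat\theta$. Put $z=\hat\theta\cdot x$, $\sigma^2=\mathrm{Var}_0(z)$ and $\lambda=\mathrm{Cov}_0(t,z)/\sigma^2$. Then $\|\lambda\hat\theta-w\|\le\mathrm{poly}(K)\delta$.

For $j=1,2$, the algorithm adds independent $\mathcal N(0,j)$ noise to $z$ and calls the result $z_j$. Before selection, $(t,z_j)$ is jointly Gaussian. Hence
$$y=\lambda_jz_j+(N_j+\xi),\qquad\lambda_j=\frac{\lambda\sigma^2}{\sigma^2+j},$$
where $N_j$ is Gaussian and independent of $(z_j,\xi)$. Its variance is at least $\lambda^2\sigma^2j/(\sigma^2+j)$. For small $\delta$, its mean and variance therefore lie in a compact subset of $\mathbb R\times(0,\infty)$ determined by $K$.

So $(z_j,y)$ is a scalar problem with zero mismatch. Its noise $N_j+\xi$ has a positive analytic density $e^{-V_j}$, whose total variation is at most that of the density of $N_j$. If $V_j$ were a polynomial of degree at most two on an interval, analyticity would make $N_j+\xi$ Gaussian. Dividing characteristic functions would then make $F$ Gaussian or a point mass, which is excluded.

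Take $t_0=0$, $r=1$, and any $y_0$ with $\int_{y_0\pm1}s>0$. On $e_0\pm8$, the function $V_j$ and its first two derivatives depend continuously on the mean and variance of $N_j$. By compactness, both scalar problems are regular with parameter $M$, once $M$ is large enough.

Proposition 4.7 estimates $\lambda_1$ and $\lambda_2$, including their signs. We recover $\lambda$ from the exact identity
$$\frac1\lambda=\frac2{\lambda_1}-\frac1{\lambda_2},$$
in the spirit of simulation-extrapolation [CS94]. Running every step to accuracy $\varepsilon/\mathrm{poly}(M)$ completes the proof. ∎

## 6 Gaussian Noise and Unions of Intervals

When the survival set is simple, the noise may be Gaussian as well. The algorithm does not need to know whether it is.

**Theorem 6.1.** *Let $f$ be log-concave and $s=\mathbf 1_S$, where $S$ is an unknown union of at most $K$ intervals. Suppose that Assumptions 2.1 and 2.2 hold, and that Assumption 2.3 holds for affine $q$. Then some algorithm achieves the guarantees of Theorem 3.1.*

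*Proof.* Sections 4.1 and 4.2 use Assumption 2.3 only through (2.3). So, as in Section 4.5, we obtain a scalar problem with $\lambda>0$ that satisfies (R1) and (R2) after enlarging $K$. We find intervals on which there is almost no truncation, and there we apply the comparable-pairs idea of [BCY83].

Partition $[-2K,2K]$ into cells of length $\ell=1/(2K^2)$, and each cell into subcells of length $h$. Draw $h^{-2}$ samples, and call a cell *full* if each of its subcells contains a label. The complement of $S$ has at most $K+1$ components. Hence every full cell $I$ has $|I\setminus S|\le2(K+1)h$.

The set $S\cap(y_0\pm r)$ contains an interval of length $2\ell$, and hence, up to endpoints, a cell $I^*$. Each subcell of $I^*$ has observed probability $\gtrsim h$. For $h\le K^{-C}$, the cell $I^*$ is thus full with probability at least $0.99$. Condition on this event.

For a positive candidate $c$ and two fresh samples, put $\zeta_i=cz_i$ and $u_i=y_i-\zeta_i$. Define
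$$D_I(c)=\mathbb E\big[\mathrm{sgn}(\zeta_1-\zeta_2)\,\mathrm{sgn}(u_1-u_2)\,\mathbf 1\{\zeta_i+u_j\in I\text{ for all }i,j\in\{1,2\}\}\big].$$
Estimate it from $h^{-2}$ independent pairs, so that the variance is at most $h^2$. Let $\hat L(c)$ be the largest absolute value of these estimates over the full cells.

Let $\pi$ be the density of $cz$ before selection. For a full cell $I$, the observed law of $(\zeta,y)$ on $\mathbb R\times I$ is within total variation $\lesssim h+\mathbb E_0|t-\rho cz|$ of the measure with density $a^{-1}\pi(\zeta)f(y-\rho\zeta)$. Up to an error of the same order, $D_I(c)$ therefore equals
$$2a^{-2}\int\pi(\zeta_1)\pi(\zeta_2)\big[f(e)f(e+p+q)-f(e+p)f(e+q)\big]\,d\zeta_1\,d\zeta_2\,du_1\,du_2.\tag{6.1}$$
Here $e=y_2-\rho\zeta_2$, $p=u_1-u_2$ and $q=(1-\rho)(\zeta_1-\zeta_2)$. The integral is over $\zeta_1>\zeta_2$ and $u_1>u_2$, with all $\zeta_i+u_j\in I$.

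Expression (6.1) vanishes for $\rho=1$. For $\rho=\lambda/c$, its bracket has constant sign by log-concavity, so we may bound its size from below on a subregion. Take $I=I^*$ and $b=\ell/(8K^2)$. Restrict $p$ and $\zeta_1-\zeta_2$ to $[b,2b]$, $y_2$ to the left half of $I^*$, and $e$ to $e_0\pm2r$.

On this region both factors $\pi$ are $\gtrsim1$, and $p+|q|\le r$. The size of the bracket is at least
$$K^{-2}\,|V(e+p+q)-V(e+p)-V(e+q)+V(e)|.$$
By Fubini's theorem, the integral of this second difference over $e\in e_0\pm2r$ is at least $p|q|\,V''(e_0\pm r)$ in absolute value. By (2.3), the size of (6.1) is thus $\gtrsim|1-\rho|\gtrsim|c-\lambda|$.

Both conclusions of Lemma 4.6 therefore hold for $\hat L$. The arguments of Proposition 4.7 and Section 4.5 finish the proof. ∎

## 7 Lower Bounds

We first show that Gaussian noise has to be excluded from Theorems 3.1 and 5.1.

**Proposition 7.1.** *Let $\|w\|=1$ and $\int s>0$. The following two models have the same observed law.*

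| Features | Coefficients | Noise | Selection |
|---|---|---|---|
| $\mathcal N(0,I)$ | $w$ | $\mathcal N(0,1)$ | $s(y)$ |
| $\mathcal N(0,I+ww^\top)$ | $3w/2$ | $\mathcal N(0,3/2)$ | $s(y)e^{-y^2/6}$ |

*Proof.* With $t=w\cdot x$, we have $\ t^2/4-(y-3t/2)^2/3-y^2/6=-(y-t)^2/2$. ∎

Next we show that log-concavity is needed for computational reasons. Let $\psi$ be the 1-periodic density of $\mathcal N(0,1/(8\pi))$ modulo 1. In the *continuous learning with errors* problem (CLWE), $w$ is uniform on the sphere of radius $\sqrt k$, and we see pairs $(x,z)$ with $x\sim\mathcal N(0,I)$ and $z\in[0,1)$. We must decide whether $z$ has conditional density $\psi(z-w\cdot x)$ or is uniform and independent of $x$.

Bruna, Regev, Song and Tang [BRST21] prove that a polynomial-time distinguisher yields polynomial-time quantum algorithms that approximate the worst-case lattice problems GapSVP and SIVP within polynomial factors. Our parameters are $\beta=1/2$ and $\gamma=\sqrt{2\pi k}\ge2\sqrt k$ in their notation. CLWE was used to prove hardness of periodic regression in [SZB21].

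**Theorem 7.2.** *For large $k$ there is a family of instances with Gaussian features, one known symmetric unimodal noise density, and the known survival set $[k,\infty)$, such that:*

- *(a) Assumptions 2.1–2.3 hold with $K=\mathrm{poly}(k)$, and $a\ge1/10$;*
- *(b) $\mathrm{poly}(k)$ samples suffice to find $\hat w$ with $\|\hat w-w\|\le1$;*
- *(c) a polynomial-time algorithm that finds such a $\hat w$ with probability $2/3$ would solve CLWE.*

*Proof.* Let $\|w\|=\sqrt k$ and $P_0=\mathcal N(-w/k,I)$. Let
$$f(e)\propto e^{-|e|/k}\big(1-\eta+\eta\,\psi(e)\big),\qquad\eta=c/k.$$
This density is even. For a small absolute constant $c$, it decreases on $(0,\infty)$.

(a) Take $t_0=0$, $y_0=k+1$ and $r=1$. The third difference of $V$ with step $1/2$, starting at $k$, has size $\Theta(\eta)$. Third differences annihilate quadratics, so Assumption 2.3 holds. The other assumptions are immediate, and $a\to\exp(-1)/2$ as $k\to\infty$.

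For (b) and (c), consider the law $Q_w$ with density proportional to
$$e^{-\|x\|^2/2}\,e^{-y/k}\,\big(1-\eta+\eta\,\psi(y-t)\big)\,\mathbf 1\{y\ge k\}.$$
The observed density is proportional to the same expression with $e^{-t/k-|y-t|/k}$ in place of $e^{-y/k}$. This factor is never larger than $e^{-y/k}$, and equals it when $t\le k$. So the observed law is within total variation $Q_w(t>k)\le2e^{-k/2}$ of $Q_w$. For polynomially many samples we may work with $Q_w$.

(b) Given $(x,y)\sim Q_w$, put $z=y\bmod1$ and keep the pair with probability $e^{(z-1)/k}$. Among the kept pairs, $x$ is standard Gaussian and $z$ has conditional density $1-\eta+\eta\psi(z-t)$. Hence
$$\mathbb E\cos\big(2\pi(z-v\cdot x)\big)=\eta\,e^{-\pi/4}\,e^{-2\pi^2\|v-w\|^2}.$$
Maximize the empirical version over a $\frac12$-net of the sphere of radius $\sqrt k$. The net has $e^{O(k\log k)}$ points, so Hoeffding's inequality proves (b).

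(c) Given a CLWE pair, replace $z$ by an independent uniform value with probability $1-\eta$. Keep the pair with probability $e^{-z/k}$. Output $y=k+N+z$, where $N$ is independent and $\Pr[N=j]\propto e^{-j/k}$ for integers $j\ge0$. In the planted case, this samples $Q_w$ exactly.

Run the estimator on such samples, and average $\cos(2\pi(z-\hat w\cdot x))$ over fresh CLWE pairs. In the planted case the mean is at least $e^{-\pi/4-2\pi^2}$ whenever the estimator succeeds. In the uniform case it is zero. This distinguishes the two cases with constant advantage. ∎

## A Missing Proof of Lemma 2.4

We use three facts from [LV07]. Marginals of an isotropic log-concave law are isotropic and log-concave. In dimension one, the density is at most $1$. In dimension two, it is at least an absolute constant on the disc $\mathcal B$ of radius $1/9$ around the origin. Assumption 2.1 follows in all three cases.

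(a) Take $t_0=0$, $r=1/(200\beta)$, and any $y_0$ with $\int_{y_0\pm r}s>0$. The quadratics form a closed subspace of the continuous functions on $e_0\pm r$, so $V$ has positive distance from them.

(b) Let $\Lambda=\log(8/a)$, so that $\Pr[|\xi|>\Lambda]\le a/4$. With probability at least $a/2$, a sample survives, has $|\xi|\le\Lambda$, and has $\theta^*\cdot x$ between its $a/8$ and $1-a/8$ quantiles. So some $z_0$ between these quantiles satisfies
$$\int_{-\Lambda}^{\Lambda}s(t_0+e)f(e)\,de\ge a/2,\qquad\text{where }t_0=\|w\|z_0.\tag{A.1}$$
By symmetry, assume $z_0\ge0$. Fix a unit $v\perp w$, and let $X=(\theta^*\cdot x,v\cdot x)$ and $R=8/\sqrt a$. Then $P_0(X_1\ge z_0+a/16)\ge a/16$ and $P_0(\|X\|>R)\le a/32$. So some point of norm at most $R$, with first coordinate at least $z_0+a/16$, has density $\Omega(a^2)$.

By log-concavity, the density is $\Omega(a^2)$ on the convex hull of this point and $\mathcal B$. The hull contains a disc of radius $a/(144R)$ whose center has first coordinate $z_0$. This gives Assumption 2.2(iii) with $r=c\,a^{3/2}/\beta$, for a small absolute constant $c$.

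By (A.1), Assumption 2.2(i) holds for some $e_0$ with $|e_0|\le\Lambda$. Assumption 2.2(ii) holds because $f=\Omega(a)$ on $e_0\pm8r$. Finally, $V'''(e)=-\frac12\mathrm{sech}^2(e/2)\tanh(e/2)$. The window $e_0\pm r$ contains an interval of length $r/2$ at distance at least $r/2$ from zero, and there $|V'''|=\Omega(ra)$. A third difference on that interval shows that $V$ is $\Omega(r^4a)$ from every quadratic.

(c) Repeat the argument with $\Lambda=\sigma\sqrt{2\log(8/a)}$. Since $r\le\sigma$, we have $f=\Omega(a^2/\beta)$ on $e_0\pm8r$. On $e_0\pm r$, the function $V$ is at distance $r^2/(4\sigma^2)$ from the affine functions. ∎

## B Future Work

Our results require continuous features, which [DSYZ21, KMKC26] do not. It would be useful to allow discrete features alongside one continuous one. Uniform and exponential noise are non-Gaussian only through the edges of their support, so Theorem 5.1 covers them but Theorem 3.1 does not. We have not optimized the exponent of $K$, and we do not derive a limiting distribution. The hexagon identity does not use linearity of the regression function, so it may also help to correct selection bias in nonlinear models.
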